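\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{introthm}{Theorem}[section]
\newtheorem{introconj}[introthm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
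\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pD}{{}^pD^{\le 0}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spd}{Spd}

\begin{document}

\title{Eichler--Shimura Relations in Each Cohomological Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the Eichler--Shimura relation of Blasius and Rogawski for Shimura varieties of abelian type: in every degree below the middle, Frobenius is already killed by an explicit proper factor of the Hecke polynomial. Torsion coefficients and non-compact varieties are allowed. The main step is to compute exactly how far the constant term functor on $\mathrm{Bun}_G$ can raise perverse degrees.
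\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a modular curve with good reduction at $p$, the Eichler--Shimura relation says that Frobenius satisfies a quadratic equation whose coefficients are Hecke operators. At level $\Gamma_0(p)$ the quadratic polynomial splits into two linear factors. Both are needed on $H^1$, but one of them already kills $H^0$. We show that the same phenomenon occurs in higher dimension, where the saving can be very large.

Let $(G,X)$ be a Shimura datum with reflex field $E$ and Hodge cocharacter $\mu$, and let $d$ be the dimension of the Shimura varieties $\Sh_K$. We assume throughout that $Z_G(\bbQ)$ is discrete in $Z_G(\bbA_f)$, which is automatic for data of Hodge type. Let $p$ be a prime, possibly $2$, such that $G$ has a reductive model over $\bbZ_p$. Put $K_p=G(\bbZ_p)$ and fix a neat level $K^p$. Let $v\mid p$ be a place of $E$ whose residue field has $q=p^n$ elements. Let $\Frob\in W_{E_v}$ be a geometric Frobenius element corresponding to $p\in E_v^\times$ under local class field theory. Cohomology is always taken over an algebraic closure, and $\ell$ is a prime different from $p$.

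The Hecke polynomial $H_{G,X}(x)$ has coefficients in the spherical Hecke algebra, and its degree is the number of Weyl conjugates of $\mu$. The conjecture of Blasius and Rogawski \cite{BR}, in the form studied by Lee \cite{Lee}, is as follows.

\begin{introconj}\label{conj}
For every $i$ we have $H_{G,X}(\Frob)=0$ on $H^i(\Sh_{K_pK^p},\bbQ_\ell)$.
\end{introconj}

This is now known for data of abelian type. To state our refinement, fix a Borel subgroup $B=TN$ of $G_{\bbZ_p}$, with half-sum of positive roots $\rho$. Let $A\subset T$ be the maximal split torus, and let $I\subset K_p$ be the pro-$p$ Iwahori subgroup, that is, the preimage of $N(\bbF_p)$. The Hecke algebra of $I$ over $\bbZ[1/p]$ contains commuting units $u_\lambda$ for $\lambda\in X_*(A)$, which are normalized $U_p$-operators (see \S\ref{sec:u}). Let $\Xi\subset X_*(T)$ be the Weyl orbit of $\mu^{-1}$, and let $\sigma$ be the Frobenius of $\Qp$. For a $\sigma^n$-orbit $Z\subset\Xi$ with $m$ elements and $\nu\in Z$, put
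\[
P_Z(x)=x^m-q^{m\,e(\nu)}u_{\tilde\nu},\qquad e(\nu)=\tfrac d2+\pair{\rho}{\nu},\qquad \tilde\nu=\sum_{j=0}^{nm-1}\sigma^j(\nu).
\]
On $K_p$-fixed vectors, $H_{G,X}(x)$ acts as $\prod_ZP_Z(x)$.

We attach a range of degrees to each factor. Let $L$ run over all Levi subgroups of $G_{\Qp}$ containing $T$, standard or not, and let $2\rho_L$ be the sum of the roots of $T$ in $L\cap B$. For $\nu\in Z$ put
\[
d^-(Z)=d+\min_L\pair{2\rho_L}{\nu},\qquad d^+(Z)=d+\max_L\pair{2\rho_L}{\nu},
\]
and define
\[
P_i^-(x)=\prod_{d^-(Z)\le i}P_Z(x),\qquad P_i^+(x)=\prod_{d^+(Z)\ge i}P_Z(x).
\]
Finally, let $\calV$ be the local system attached to a continuous representation of $K^p$ on a finitely generated module over $\bbZ_\ell$ or $\bbQ_\ell$. Our main result is the following.

\begin{introthm}\label{main}
Let $(G,X)$ be of abelian type, and let $i\ge0$.
\begin{enumerate}
\item We have $P_i^-(\Frob)=0$ on $H^i(\Sh_{IK^p},\calV)$.
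\item We have $P_i^+(\Frob)=0$ on $H^i_c(\Sh_{IK^p},\calV)$.
\item Let $\varepsilon$ be the idempotent attached to $K_p$, so that $\varepsilon P_i^\pm(x)\varepsilon$ are monic polynomials over the spherical Hecke algebra. If $\calV$ is a $\bbQ_\ell$-local system or $\ell\nmid[K_p:I]$, they kill $\Frob$ on the corresponding cohomology groups of $\Sh_{K_pK^p}$. In general this holds after multiplying the polynomials by $[K_p:I]$.
\end{enumerate}
\end{introthm}

Part (1) implies Conjecture \ref{conj}, and our proof does not use the known cases of the conjecture. The dominant element of $\Xi$ has $d^-=d$, so $P_i^-$ is a proper factor of the Hecke polynomial for every $i<d$. Similarly $P_i^+$ is a proper factor for every $i>d$. For compact varieties the relation is therefore improved in all degrees but the middle one. The following examples are computed in \S\ref{sec:examples}.
\begin{itemize}
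\item For Siegel modular varieties of genus $g$, the Hecke polynomial has degree $2^g$. For $i<g$, the degree of $P_i^-$ is the number of sets of positive integers with sum at most $i/2$. This is independent of $g$.
\item For Hilbert modular varieties of dimension $g$ with $p$ inert and $i<g$, the degree drops from $2^g$ to $\sum_{j\le i/2}\binom gj$.
\item For ball quotients with $G_{\Qp}$ split and $i\le d$, it drops from $d+1$ to $i+1$. Here we also obtain shifted relations $H_{G,X}(p^j\Frob)=0$ for $0\le j\le d-i$; see Corollary \ref{cor:shift}.
\end{itemize}

We deduce Theorem \ref{main} from a description of Jacquet modules, for which $G_{\Qp}$ need only be quasi-split. Let $E_\nu\supset E_v$ be the field of definition of $\nu\in\Xi$, and let $r_\nu$ be the composite
\[
W_{E_\nu}\longrightarrow E_\nu^\times\xrightarrow{\ \nu\ }T(E_\nu)\xrightarrow{\ \mathrm{Nm}\ }T(\Qp).
\]
The first map sends geometric Frobenius elements to uniformizers. We write $|\gamma|$ for the normalized absolute value of the image of $\gamma$ in $E_\nu^\times$.

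\begin{introthm}\label{jacquet}
Let $(G,X)$ be of abelian type with $G_{\Qp}$ quasi-split, and let $\calV$ be finite. The $N(\Qp)$-coinvariants of $\varinjlim_{K_p'}H^i_c(\Sh_{K_p'K^p},\calV)$ have a $T(\Qp)\times W_{E_v}$-stable filtration with graded pieces $\mathrm{gr}_Z$, indexed by the $W_{E_v}$-orbits $Z\subset\Xi$, such that:
\begin{enumerate}
\item $\mathrm{gr}_Z$ is a subquotient of a module $\bigoplus_{\nu\in Z}V^i_\nu$ whose summands are permuted by $W_{E_v}$, and $\gamma\in W_{E_\nu}$ acts on $V^i_\nu$ as $|\gamma|^{-e(\nu)}r_\nu(\gamma)$;
\item $\mathrm{gr}_Z=0$ if $i>d^+(Z)$.
\end{enumerate}
\end{introthm}

The integer $\pair{2\rho_L}{\nu}$ is the weight of a principal $\mathrm{SL}_2$ of the dual group of $L$ on the weight line of $\nu$. For an automorphic representation with this Arthur $\mathrm{SL}_2$, the conjectures of Arthur and Kottwitz \cite{Ko90} place that line in degree $d+\pair{2\rho_L}{\nu}$. So the ranges above are the ones that automorphic forms suggest, although they hold for torsion classes as well. We prove that they are optimal for the underlying local problem (Corollary \ref{cor:cells}). We do not prove that every endpoint is attained on a global Shimura variety, and we do not claim that $P_i^\pm$ are minimal polynomials.

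\subsection*{Previously known results}
Cases of Conjecture \ref{conj} were obtained from the geometry of $p$-isogenies by Faltings--Chai \cite{FC}, Wedhorn \cite{Wed}, B\"ultel \cite{Bul} and others. Lee \cite{Lee} proved it for data of Hodge type satisfying a Hodge--Newton decomposability condition, and for Hilbert modular varieties at inert primes. Wu \cite{Wu1,Wu2} treated all data of Hodge type, including intersection cohomology, and Koshikawa \cite{KosES} proved an analogue for local Shimura varieties. Using Igusa stacks, Daniels--van Hoften--Kim--Zhang \cite{DHKZ1,DHKZ2} and van den Hove \cite{vdH} extended the relation to Iwahori level, torsion coefficients and data of abelian type; see also \cite{CHZ}. These results use the full Hecke polynomial in every degree.

Constraints depending on the degree have mostly taken the form of vanishing theorems for generic Hecke eigenvalues \cite{CS1,CS2,KosGen,HL,YZ}. Koshikawa and Shin have conjectured extensions beyond the generic case; see \cite[Remark 1.8]{CHZ}. For Harris--Taylor varieties, Boyer \cite{Boy} and Koshikawa \cite{KosHT} restrict the Frobenius eigenvalues attached to mod $\ell$ classes of a given degree; see also \cite{Liu}. Their results are the closest antecedents of Theorem \ref{main} that we know.

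\subsection*{Method of proof}
The Igusa stack expresses the cohomology of the Shimura variety as the cohomology of a flag variety, with coefficients in a complex $\calF$ pulled back from the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. We cut the flag variety into Schubert cells, which are indexed by $\Xi$. The Jacquet module of the cohomology of a cell is a stalk of the constant term of $\calF$ on $\Bun_T$, so the Weil group acts on it through class field theory. This produces the factors $P_Z$. It then remains to find the degrees in which a given cell can contribute, and this is answered by a local theorem.

\begin{introthm}\label{local}
Let $G$ be quasi-split over $\Qp$ and let $\nu\in X_*(T)$. If a complex of $\bbZ/\ell^r$-modules on $\Bun_G$ lies in perverse degrees $\le0$, then the stalk of its unnormalized constant term at the $T$-bundle attached to $\nu$ lies in degrees at most
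\[
\pair{2\rho}{\nu}+\max_L\pair{2\rho_L}{\nu}.
\]
This bound is attained for every $\nu$.
\end{introthm}

To prove it we turn a parabolic reduction into the Harder--Narasimhan reduction, one simple root at a time. The cost of each step is read off from the smooth charts of Fargues and Scholze, and the total cost is bounded by a linear program. The procedure is modelled on the straightening of lattice paths in the elliptic Hall algebra \cite{BS}.

Several other ideas are borrowed. Schubert cells in the Hodge--Tate period domain were used to bound cohomological degrees in \cite{CGH}. The comparison with constant terms is the minuscule case of the familiar interaction of Hecke and Eisenstein functors \cite{BG,Ham,HHS}. The perverse degree of $\calF$ is bounded by an argument of Caraiani and Scholze \cite{CS1}.

\subsection*{Structure of article}
In Section 2 we factor the Hecke polynomial and prove the root-theoretic inequalities we need. Section 3 proves Theorem \ref{local}, and Section 4 applies it to Schubert cells. These three sections are purely local. Section 5 recalls Igusa stacks and bounds the stalks of $\calF$. Theorems \ref{jacquet} and \ref{main} are proved in Section 6.

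\section{The Hecke polynomial and its factors}

\subsection{Preliminaries}
In Sections 2--4, $G$ is a quasi-split connected reductive group over $\Qp$, with $A\subset T\subset B=TN$ as above. Roots are absolute roots, and Levi subgroups are Levi factors of parabolic subgroups defined over $\Qp$. Put $\fa=X_*(A)\otimes\bbR$. The Levi subgroups containing $T$ are the centralizers of the elements of $\fa$. We write $\bar\nu\in\fa$ for the Galois average of $\nu\in X_*(T)$, and we fix an inner product on $X_*(T)\otimes\bbR$ invariant under the Weyl and Galois groups.

For a simple root $\alpha$, let $M_\alpha$ be the standard Levi subgroup whose simple roots are the Galois conjugates of $\alpha$, and let $s_\alpha$ be the longest element of its Weyl group. The positive roots of $M_\alpha$ restrict on $\fa$ to positive multiples of $\alpha$, and $s_\alpha$ permutes the remaining positive roots. On $\fa$ it acts as a reflection: $x-s_\alpha x$ is a positive multiple of $\pair{\alpha}{x}\bar\alpha^\vee$.

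\subsection{The operators $u_\lambda$}\label{sec:u}
In this subsection and the next, $G$ is unramified. Hecke algebras act on the left on invariant vectors. For dominant $\lambda\in X_*(A)$ put
\[
u_\lambda=p^{-\pair{2\rho}{\lambda}}[I\lambda(p)I],\qquad u'_{-\lambda}=p^{-\pair{2\rho}{\lambda}}[I\lambda(p)^{-1}I].
\]
By the Iwahori--Matsumoto presentation \cite{Vig}, these elements are multiplicative in $\lambda$ and invertible over $\bbZ[1/p]$. So $u$ and $u'$ extend to homomorphisms on $X_*(A)$. For $f$ in the spherical Hecke algebra put
\[
\dot S(f)=\sum_{\lambda\in X_*(A)}f_\lambda u_\lambda,\qquad f_\lambda=\int_{N(\Qp)}f(\lambda(p)n)\,dn,
\]
where $N(\bbZ_p)$ has volume $1$. Let $B'=TN'$ be the opposite Borel subgroup. A subscript $N$ denotes unnormalized $N(\Qp)$-coinvariants. This is an exact functor on smooth representations over $\bbZ[1/p]$.

\begin{lemma}\label{lem:jacquet}
Let $V$ be a smooth representation of $G(\Qp)$ over $\bbZ[1/p]$. The map $V^I\to V_N$ is injective and carries $u_\lambda$ to $\lambda(p)$. The same holds for $N'$ and $u'_\lambda$. A spherical Hecke operator $f$ acts on $V^{K_p}$ as $\dot S(f)$.
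\end{lemma}

\begin{proof}
Let $\lambda$ be dominant, and put $t=\lambda(p)$ and $N_0=I\cap N(\Qp)$. By the Iwahori factorization, $ItI$ is the disjoint union of the $p^{\pair{2\rho}{\lambda}}$ cosets $ntI$ with $n\in N_0/tN_0t^{-1}$. So $u_\lambda w$ is obtained by averaging $w\in V^I$ over $t^{-1}N_0t$ and then applying $t$. In particular it has the same image in $V_N$ as $tw$. If $w$ maps to zero, the average vanishes for sufficiently regular $\lambda$, and then $w=0$ because $u_\lambda$ is invertible. The argument for $N'$ is identical. Finally, for $w\in V^{K_p}$ the Iwasawa decomposition shows that $fw$ and $\dot S(f)w$ have the same image in $V_N$.
\end{proof}

\subsection{Factors of $H_{G,X}(x)$}
Let $r$ be the representation of $\hat G\rtimes\langle\sigma^n\rangle$ which is irreducible on $\hat G$ with weights $\Xi$, and in which $\sigma^n$ acts trivially on the highest weight line. Then
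\[
H_{G,X}(x)=\det\bigl(x-q^{d/2}r((\hat g\rtimes\sigma)^n)\bigr).
\]
Its coefficients are viewed as Hecke operators through the Satake isomorphism, under which $f$ corresponds to the function $\sum_\lambda p^{-\pair{\rho}{\lambda}}f_\lambda\,\lambda(\hat t)$ of $\hat t\in\hat T$. The following is well known; compare \cite[Proposition 2.7]{Wed} and \cite[\S2.3]{Lee}.

\begin{proposition}\label{prop:factor}
We have $\dot S(H_{G,X})(x)=\prod_ZP_Z(x)$.
\end{proposition}

\begin{proof}
The element $(\hat t\rtimes\sigma)^n$ cyclically permutes the $m$ weight lines indexed by $Z$. The line of $\nu\in Z$ is the translate of the highest weight line by the Tits representative of a Weyl group element fixed by $\sigma^{nm}$. Hence $\sigma^{nm}$ acts trivially on it, and $(\hat t\rtimes\sigma)^{nm}$ acts on it by $\tilde\nu(\hat t)$. So $Z$ contributes the factor $x^m-q^{md/2}\tilde\nu(\hat t)$. Applying $\dot S$ replaces $\tilde\nu(\hat t)$ by $p^{\pair{\rho}{\tilde\nu}}u_{\tilde\nu}=q^{m\pair{\rho}{\nu}}u_{\tilde\nu}$.
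\end{proof}

\subsection{The amplitude function}
For $x\in\fa$ define
\[
a(x)=\max_{L\supset T}\pair{2\rho_L}{x}\ \ge 0,
\]
so that $d^+(Z)=d+a(\bar\nu)$ for $\nu\in Z$. A \emph{presentation} of $x$ is an expression
\[
x=z+\sum_{\beta\in\Sigma}c_\beta\bar\beta^\vee,
\]
where $z\in\fa$, $\Sigma$ is a set of positive roots, and $c_\beta\ge0$ and $\pair{\beta}{z}\ge0$ for all $\beta\in\Sigma$. Its \emph{weight} is $2\sum c_\beta$.

\begin{lemma}\label{lem:LP}
The largest weight of a presentation of $x$ is $a(x)$. More precisely, let $L$ be minimal among the Levi subgroups attaining $a(x)$. Then $x$ has a presentation of weight $a(x)$ in which $z$ is central in $L$, $\Sigma$ is the set of simple roots of $L$, and all $c_\beta$ are positive.
\end{lemma}

\begin{proof}
We show that weights are at most $a(x)$ by induction on $|\Sigma|$. For fixed $x$ and $\Sigma$, the presentations form a polyhedron in $\bbR^\Sigma$ cut out by $2|\Sigma|$ inequalities. It is bounded. Indeed, $y=x-z$ has non-negative inner product with $z$, so $\|y\|\le\|x\|$, and $\sum c_\beta\le\pair{\rho}{y}$. The weight is therefore largest at a vertex, where at least $|\Sigma|$ of the inequalities are equalities. If some $c_\beta$ vanishes there, we conclude by induction. Otherwise $\pair{\beta}{z}=0$ for all $\beta\in\Sigma$. Then $\Sigma$ consists of positive roots of the centralizer $M$ of $z$, and
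\[
2\sum c_\beta\le\sum c_\beta\pair{2\rho_M}{\beta^\vee}=\pair{2\rho_M}{x}\le a(x).
\]

Now let $L$ and $\Sigma$ be as in the statement. Write $x=z+\sum_\Sigma c_\beta\bar\beta^\vee$ with $z$ central in $L$ and with Galois-invariant real coefficients. Then $2\sum c_\beta=\pair{2\rho_L}{x}=a(x)$. Given $\beta\in\Sigma$, let $L_0\subset L$ be the Levi subgroup obtained by deleting the Galois orbit of $\beta$. The weight $\rho_L-\rho_{L_0}$ is positive on the deleted simple coroots, and it vanishes on the other ones and on $z$. By minimality of $L$ it is positive on $x$. Hence $c_\beta>0$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\alpha$ be a simple root, let $x\in\fa$ satisfy $\pair{\alpha}{x}\ge0$, and let $\epsilon\ge0$. Then
\[
a(x+\epsilon\bar\alpha^\vee)\ge\max\{a(x),a(s_\alpha x)\}+2\epsilon .
\]
\end{lemma}

\begin{proof}
Take a presentation of $x$ or of $s_\alpha x$ whose weight is the maximum on the right. If $\pair{\alpha}{z}<0$, then $\Sigma$ contains no root of $M_\alpha$, so applying $s_\alpha$ gives a presentation of the other vector with the same weight. We may thus assume $\pair{\alpha}{z}\ge0$. Both $x$ and $s_\alpha x$ become $x+\epsilon\bar\alpha^\vee$ after adding $c\bar\alpha^\vee$ for some $c\ge\epsilon$. Adding this term gives a presentation of $x+\epsilon\bar\alpha^\vee$, to which we apply Lemma \ref{lem:LP}.
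\end{proof}

\begin{proposition}\label{prop:potential}
Let $M$ be a standard Levi subgroup. Let $x,x'\in\fa$ be $M$-dominant, with $x-x'$ a non-negative combination of simple coroots of $M$. Then, for every $w$ in the relative Weyl group of $M$,
\[
a(wx')+\pair{2\rho_M}{x-x'}\le a(x).
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:step} with $\epsilon=0$ gives $a(wx')\le a(x')$, so we may take $w=1$. By continuity we may translate $x$ and $x'$ slightly and assume that both are strictly $M$-dominant. Write $x-x'=\sum c_\alpha\bar\alpha^\vee$, where $\alpha$ runs over the simple roots of $M$ and $c_\alpha\ge0$. Pass from $x'$ to $x$ by adding the vectors $c_\alpha\bar\alpha^\vee/R$ in turn, and repeating this $R$ times. For large $R$ the path stays close to the segment from $x'$ to $x$, hence inside the $M$-dominant cone. Applying Lemma \ref{lem:step} to each step shows that $a$ increases by at least $2\sum c_\alpha=\pair{2\rho_M}{x-x'}$.
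\end{proof}

\subsection{Examples}\label{sec:examples}
For $\nu\in\Xi$ there are $d$ roots $\beta$ with $\pair{\beta}{\nu}=1$, and $e(\nu)$ of them are positive. Suppose that $e_L$ of these $d$ roots are positive roots of $L$, and that $o_L$ of them lie outside $L$. Then
\[
d+\pair{2\rho_L}{\nu}=2e_L+o_L .
\]
In particular $e(\nu)\le d^-(Z)\le\min\{d,2e(\nu)\}$.

For $\mathrm{GSp}_{2g}$, choose coordinates in which these $d$ roots are $z\mapsto z_j+z_k$ for $j\le k$. Let $L$ be the centralizer of a vector $z$ with, say, $z_1\ne0$. For each $j$ one of $2z_j$ and $z_1+z_j$ is non-zero, so $o_L\ge g$. Thus for $i<g$ we have $d^-(\{\nu\})\le i$ exactly when $2e(\nu)\le i$. The numbers $e(\nu)$ are the sums of the subsets of $\{1,\dots,g\}$.

For a Hilbert modular variety at an inert prime, only $L=T$ and $L=G$ occur. So $d^-(Z)=\min\{g,2e(\nu)\}$, and $e$ takes the value $j$ on $\binom gj$ elements of $\Xi$.

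For a ball quotient with $G$ split, $\Xi=\{\nu_0,\dots,\nu_d\}$ with $e(\nu_j)=j$. The Levi subgroup with coroots $\nu_k-\nu_l$ for distinct $k,l\ge j$ shows that $d^-(\{\nu_j\})=j$.

\section{Constant terms on $\Bun_G$}

\subsection{Preliminaries}
Let $k=\bar\bbF_p$ and $\Lambda=\bbZ/\ell^r$. We work with v-stacks over $*=\Spd k$ and with derived categories of \'etale $\Lambda$-modules. All functors are derived, and \emph{smooth} means $\ell$-cohomologically smooth. For $!$-pushforward along non-representable maps we use the formalism of \cite{GHW}, as in \cite{HHS}. We will use the following consequence of the adjunction between $f_!$ and $f^!$:
\begin{equation}\label{eq:smooth}
\text{if $Y$ is smooth of dimension $s$, then $R\Gamma_c(Y,-)$ maps $D^{\le0}$ into $D^{\le2s}$.}
\end{equation}

\subsubsection{}
Let $M$ be a standard Levi subgroup. For $c\in B(M)$, let $x_c\in\fa$ be the \emph{$M$-antidominant} representative of the Newton point, and put $d_c=-\pair{2\rho_M}{x_c}\ge0$. The class $c$ comes from a basic class, with Newton point $x_c$, in the centralizer of $x_c$ in $M$ \cite[\S6]{Ko85}. Slopes of bundles are the negatives of Newton slopes. With this convention, Harder--Narasimhan reductions are reductions to standard parabolic subgroups.

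We recall three facts.
\begin{enumerate}
\item[(a)] The stratum $\Bun_M^c$ is the classifying stack of a group $\tilde J_c^{>0}\rtimes J_c(\Qp)$, where $\tilde J_c^{>0}$ is an iterated extension of positive Banach--Colmez spaces of total dimension $d_c$. The stratum is smooth of dimension $-d_c$, and sheaves on it are smooth representations of $J_c(\Qp)$ \cite[III.5.1, III.5.3, IV.1.22, V.2.2]{FS}.
\item[(b)] Consider the stack of $M$-bundles with a filtration in the order opposite to the Harder--Narasimhan order, whose graded bundle is of type $c$. Its map to $\Bun_M$ is smooth of dimension $d_c$ \cite[V.3.4, V.3.7]{FS}. The image consists of generizations $c_1$ of $c$. These are finite in number and satisfy $c_1\le c$ for the dominance order on Newton points \cite[III.2.3, III.2.7]{FS}.
\item[(c)] Let $Q$ be the standard parabolic subgroup with Levi factor $M$, and consider the maps $\fq:\Bun_Q\to\Bun_G$ and $\fp:\Bun_Q\to\Bun_M$. The map $\fp$ is smooth, of dimension $\pair{2\rho-2\rho_M}{x_c}$ over $c$, and its dualizing complex is pulled back from $\Bun_M$ \cite{HI}.
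\end{enumerate}

\subsubsection{}
Put $\CT_M=\fp_!\fq^*$. Fix a complex $\calF$ on $\Bun_G$. For $c\in B(M)$, let $t(M,c)\in\bbZ\cup\{\pm\infty\}$ be the supremum of the degrees in which the stalk of $\CT_M\calF$ at $c$ is non-zero. Put
\[
n(M,c)=t(M,c)-\pair{2\rho-2\rho_M}{x_c}-d_c .
\]
By definition, $\calF\in\pD$ means that $n(G,b)\le0$ for all $b\in B(G)$.

\subsection{Changing the Levi subgroup}

\begin{lemma}\label{lem:change}
Let $M\subset M'$ be standard Levi subgroups, and let $R$ be the set of positive roots of $M'$ which are not in $M$. Let $c\in B(M)$ be basic, with image $c'\in B(M')$, and put $x=x_c$.
\begin{enumerate}
\item If $\pair{\beta}{x}<0$ for all $\beta\in R$, then $n(M,c)=n(M',c')$.
\item If $\pair{\beta}{x}=0$ for all $\beta\in R$, then $n(M,c)\le n(M',c')$.
\item If $\pair{\beta}{x}>0$ for all $\beta\in R$, then
\[
n(M,c)\le\max_{c_1\le c'}\bigl(n(M',c_1)+d_{c'}-d_{c_1}\bigr).
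\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\subset Q'$ be the corresponding parabolic subgroups, so that $\Bun_Q=\Bun_{Q'}\times_{\Bun_{M'}}\Bun_{Q\cap M'}$. Put $\calG=\CT_{M'}\calF$, and let $Y$ be the fiber of $\Bun_{Q\cap M'}\to\Bun_M$ over the point $c$. By base change, the stalk of $\CT_M\calF$ at $c$ is $R\Gamma_c(Y,\calG)$. The term $\pair{2\rho-2\rho_{M'}}{\cdot}$ takes the same value on all the Newton points that occur below. So in comparing the values of $n$ we need only keep track of $\pair{2\rho_{M'}}{x}$, which equals $-d_{c'}$, $0$ and $d_{c'}$ in the three cases.

(1) The vector bundles attached to the unipotent radical of $Q\cap M'$ have positive slopes, so $Y=[*/\tilde J_{c'}^{>0}]$. By (a) the pullback of $\calG$ to $Y$ is constant. Since $R\Gamma_c(\tilde J_{c'}^{>0},\Lambda)\cong\Lambda[-2d_{c'}]$, we have $R\Gamma_c(Y,\Lambda)\cong\Lambda[2d_{c'}]$. Hence $t(M,c)=t(M',c')-2d_{c'}$, as required.

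(2) Now these bundles are semistable of slope zero, so $Y=[*/U(\Qp)]$ for a unipotent subgroup $U\subset J_{c'}$. The functor $R\Gamma_c(Y,-)$ takes coinvariants and is exact. Hence $t(M,c)\le t(M',c')$.

(3) Here $[Y/J_c(\Qp)]$ is the stack in (b) for $c'$. Let $Y_1\subset Y$ be the preimage of the stratum of some $c_1\le c'$, and let $J\subset J_c(\Qp)$ be an open pro-$p$ subgroup. By (a) and (b), the stack $[Y_1/J]$ is smooth of dimension $d_{c'}-d_{c_1}$. By \eqref{eq:smooth}, the complex $R\Gamma_c(Y_1,\calG)^J=R\Gamma_c([Y_1/J],\calG)$ lies in degrees at most
\[
t(M',c_1)+2d_{c'}-2d_{c_1}.
\]
The action of $J_c(\Qp)$ is smooth, so the same bound holds for $R\Gamma_c(Y_1,\calG)$. We conclude by excision.
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
If $\calF\in\pD$, then $n(M,c)\le a(x_c)$ for all $M$ and $c\in B(M)$. Moreover, $n(M,c)=-\infty$ unless $\calF$ has a non-zero stalk at some $b$ with $\pair{\rho}{x_b}\le\pair{\rho}{x_c}$.
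\end{theorem}

\begin{proof}
The Newton points of all standard Levi subgroups lie in one lattice in $\fa$, so a ball around the origin contains finitely many of them. We fix such a ball and argue by induction on $\pair{\rho}{x}$, where $x=x_c$. By Lemma \ref{lem:change}(1) we may replace $M$ by the centralizer of $x$ in $M$, and so assume that $c$ is basic.

Suppose first that $x$ is antidominant for $G$. Its centralizer $M'$ is standard and contains $M$. Apply Lemma \ref{lem:change}(2) to $M\subset M'$, and then Lemma \ref{lem:change}(1) to $M'\subset G$. We get $n(M,c)\le n(G,b)\le0$, where $b$ is the image of $c$ and $x_b=x$. Both assertions follow.

Otherwise there is a simple root $\alpha$ with $\pair{\alpha}{x}>0$. Let $M'$ be generated by $M$ and $M_\alpha$. Then Lemma \ref{lem:change}(3) applies, $x$ is $M'$-dominant, and $d_{c'}>0$. Let $c_1\le c'$, and let $x'$ be its $M'$-dominant Newton point. We have $\|x_{c_1}\|\le\|x\|$ and
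\[
\pair{2\rho}{x_{c_1}}=\pair{2\rho}{x}-d_{c'}-d_{c_1}<\pair{2\rho}{x}.
\]
So the inductive hypothesis applies to $(M',c_1)$, which gives the second assertion. Together with Proposition \ref{prop:potential} it also gives
\begin{equation}\label{eq:cost}
n(M',c_1)+d_{c'}-d_{c_1}\le a(x_{c_1})+\pair{2\rho_{M'}}{x-x'}\le a(x),
\end{equation}
which proves the first.
\end{proof}

\subsection{The bound is attained}
For $\nu\in X_*(T)$, let $[\nu]$ be its image in $B(T)$, the group of Galois coinvariants of $X_*(T)$. Its Newton point is $\bar\nu$. The next result completes the proof of Theorem \ref{local}. It is not needed for Theorems \ref{main} and \ref{jacquet}.

\begin{proposition}\label{prop:sharp}
For every $\nu\in X_*(T)$ there is an $\calF\in\pD$ with $n(T,[\nu])=a(\bar\nu)$.
\end{proposition}

\begin{proof}
Put $x=\bar\nu$. We use induction on $\pair{\rho}{x}$ within an orbit of the relative Weyl group. Among the pairs $(L,z)$ given by Lemma \ref{lem:LP}, choose one with $\pair{\rho}{z}$ as small as possible.

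\emph{Case 1: $z$ is antidominant.} The centralizer $M$ of $z$ is standard and contains $L$. As in the proof of Lemma \ref{lem:LP}, the number $s=\pair{2\rho_M}{x}$ is at least the weight of the presentation, so $s=a(x)$. Let $Y$ be the fiber of $\Bun_{B\cap M}\to\Bun_T$ over $[\nu]$. By (c), $H_c^{2s}(Y,\Lambda)\ne0$. Hence $H^{2s}_c(Y_c,\Lambda)\neq0$ for the preimage $Y_c$ of some stratum $\Bun_M^c$. Apply Theorem \ref{thm:upper} to the group $M$ and the extension by zero of $\Lambda[-d_c]$ from this stratum. It gives $2s+d_c\le s+a(x)$. So $c$ is basic, and its Newton point is $z$.

Let $b\in B(G)$ be the image of $c$, and let $\calF$ be the extension by zero of $\chi[-d_b]$ for a character $\chi$ of $J_b(\Qp)$. By the proof of Lemma \ref{lem:change}(1), we can choose $\chi$ so that $\CT_M\calF$ restricts to $\Lambda[d_b]$ on $\Bun_M^c$. Every other point $c_1$ of the same component of $\Bun_M$ has $\pair{\rho}{x_{c_1}}<\pair{\rho}{z}$, so $\CT_M\calF$ vanishes there by Theorem \ref{thm:upper}. Thus the stalk of $\CT_T\calF$ at $[\nu]$ is $R\Gamma_c(Y_c,\Lambda)[d_b]$. It is non-zero in degree $2s-d_b=\pair{2\rho}{x}+a(x)$.

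\emph{Case 2: $\pair{\alpha}{z}>0$ for a simple root $\alpha$.} Then $L$ contains no root of $M_\alpha$, so $\rho_{s_\alpha L}=s_\alpha\rho_L$ and $a(s_\alpha x)\ge a(x)$. We claim that $\pair{\alpha}{x}>0$.

If $\pair{\alpha}{x}=0$, the pair $(s_\alpha L,s_\alpha z)$ contradicts our choice. If $\pair{\alpha}{x}<0$, the inequality $\pair{\rho_{s_\alpha L}}{x}\le\pair{\rho_L}{x}$ forces $\pair{\rho_L}{\alpha^\vee}\le0$. Write $\bar\alpha^\vee=z'+\sum_\Sigma m_\beta\bar\beta^\vee$ with $z'$ central in $L$, so that $\sum m_\beta=\pair{\rho_L}{\alpha^\vee}\le0$. For small $\epsilon>0$,
\[
x=(z-\epsilon z')+\epsilon\bar\alpha^\vee+\sum_{\beta\in\Sigma}(c_\beta-\epsilon m_\beta)\bar\beta^\vee
\]
is then a presentation of weight greater than $a(x)$. This contradicts Lemma \ref{lem:LP} and proves the claim.

By Lemma \ref{lem:step} we now have $a(s_\alpha x)=a(x)$. By induction there is an $\calF\in\pD$ with $n(T,[s_\alpha\nu])=a(x)$. The classes $[\nu]$ and $[s_\alpha\nu]$ have the same image $c'\in B(M_\alpha)$, and $n(M_\alpha,c')=a(x)$ by Lemma \ref{lem:change}(1). Consider the proof of Lemma \ref{lem:change}(3) for $[\nu]$ and $T\subset M_\alpha$. The preimage of $c'$ in $Y$ is the single closed point given by the split bundle, since on that locus the Harder--Narasimhan filtration splits the given filtration. This point has non-zero cohomology in degree $\pair{2\rho}{x}+a(x)$. By \eqref{eq:cost}, its open complement has no compactly supported cohomology above this degree. The excision sequence gives $n(T,[\nu])=a(x)$.
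\end{proof}

\section{Schubert cells}

\subsection{Preliminaries}
Let $C$ be a completed algebraic closure of $\Qp$, with residue field $k$. For a variety or diamond $Y$ over a finite extension $F$ of $\Qp$, put $Y^\natural=(Y^\diamondsuit/\varphi^{\bbZ})\times\Spd k$, where $\varphi$ is the absolute Frobenius. This lies over $\Div_F=[\Spd C/W_F]$, and its pullback to $\Spd C$ is $Y_C$. So $W_F$ acts on the cohomology of $Y_C$ with coefficients in any complex on $Y^\natural$. For sheaves coming from $Y$ this is the usual Galois action.

Let $\mu$ be a minuscule cocharacter, with $d$, $\Xi$ and $E_v$ as before. Let $\Fl$ be the orbit of $\mu^{-1}(\xi)$ under $L^+G$ in the $B_{\mathrm{dR}}^+$-affine Grassmannian, where $\xi$ is a uniformizer of $B_{\mathrm{dR}}^+$. It is a flag variety of dimension $d$ over $E_v$ \cite[19.4.2]{SW}. Modifying the trivial bundle gives a map
\[
\BL:[\Fl^\natural/G(\Qp)]\longrightarrow\Bun_G .
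\]
For $\nu\in\Xi$, let $\Fl_\nu$ be the orbit of $\nu(\xi)$ under $L^+B$. This is a Schubert cell defined over $E_\nu$. Its coordinates are given by the positive roots $\beta$ with $\pair{\beta}{\nu}=1$, so it is an affine space of dimension $e(\nu)$. For a complex $\calF$ on $\Bun_G$ put
\[
V^i_\nu(\calF)=H^i_c(\Fl_{\nu,C},\BL^*\calF)_N .
\]
This is a representation of $T(\Qp)\times W_{E_\nu}$.

\subsection{The congruence relation on one cell}

\begin{proposition}\label{prop:cell}
Every $\gamma\in W_{E_\nu}$ acts on $V^i_\nu(\calF)$ as $|\gamma|^{-e(\nu)}r_\nu(\gamma)$. As a $\Lambda$-module, $V^i_\nu(\calF)$ is the cohomology in degree $i-d+\pair{2\rho}{\nu}$ of the stalk of $\CT_T\calF$ at $[\nu]$.
\end{proposition}

\begin{proof}
Put $F=E_\nu$ and $e'=d-e(\nu)$. Let $\calY$ be the stack of modifications of $B$-bundles $\calP_0\dashrightarrow\calP$ at a point of $\Div_F$, of relative position $L^+B\,\nu(\xi)\,L^+B$, such that $\calP_0/N$ is fiberwise trivial. The last condition is equivalent to $\calP/N$ being of type $[\nu]$. Remembering $\calP_0/N$ and the point gives a map
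\[
f:\calY\longrightarrow[*/T(\Qp)]\times\Div_F .
\]
Pull $\calF$ back to $\calY$ using $\calP$. We compute $f_!\calF$ in two ways.

First we project to $\calP_0$. The structure sheaf of the Fargues--Fontaine curve has $H^0=\Qp$ and, locally on the base, $H^1=0$. So the possible $\calP_0$ form the stack $[*/B(\Qp)]$, and $\calY=[\Fl_\nu^\natural/B(\Qp)]$. The $!$-pushforward along $[*/B(\Qp)]\to[*/T(\Qp)]$ is $V\mapsto V_N\otimes\delta^{-1}$, where $\delta=|2\rho|_p$. To see the twist, note that this functor takes $C_c^\infty(B(\Qp))$ to $C_c^\infty(T(\Qp))$, compatibly with right translations, while integration over $N(\Qp)$ identifies the coinvariants of the former with $C_c^\infty(T(\Qp))\otimes\delta$. Thus
\begin{equation}\label{eq:first}
\calH^i(f_!\calF)=V^i_\nu(\calF)\otimes\delta^{-1}.
\end{equation}

Next we project to $\calP$. Let $h:\calY\to\fp^{-1}(\Bun_T^{[\nu]})\times\Div_F$ be this projection. It is a fibration with connected structure group $L^+B$. Its fiber $L^+B\,\nu(\xi)^{-1}L^+B/L^+B$ is an affine space of dimension $e'$. So $h_!\Lambda=\Lambda(-e')[-2e']$. Modification of $T$-bundles by $\nu$ is an isomorphism from $[*/T(\Qp)]\times\Div_F$ to $\Bun_T^{[\nu]}\times\Div_F$, and it identifies $f$ with $(\fp\times1)\circ h$. Let $\tau$ be its first component. By base change and the projection formula,
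\begin{equation}\label{eq:second}
f_!\calF=\tau^*(\CT_T\calF)(-e')[-2e'].
\end{equation}
Since $2e'=d-\pair{2\rho}{\nu}$, the second assertion follows.

We have $\Bun_T^{[\nu]}\cong[*/T(\Qp)]$, and $\tau$ is induced by the homomorphism $(t,\gamma)\mapsto t\,r_\nu(\gamma)$. This is geometric local class field theory: by functoriality it reduces to the torus $\mathrm{Res}_{F/\Qp}\mathbb G_m$, where the relevant torsor on $\Div_F$ is the Lubin--Tate tower \cite[II.2.4, IX.6.5]{FS}. So $\gamma$ acts on the cohomology of \eqref{eq:second} as $|\gamma|^{-e'}r_\nu(\gamma)$. Finally, $\delta(r_\nu(\gamma))=|\gamma|^{\pair{2\rho}{\nu}}$ and $e'+\pair{2\rho}{\nu}=e(\nu)$. Comparing with \eqref{eq:first} gives the first assertion.
\end{proof}

\begin{remark}
The signs can be checked on $\calF=\Lambda$. Then $V_\nu^{2e(\nu)}=\Lambda(-e(\nu))$ with trivial action of $T(\Qp)$, as the proposition predicts. Replacing $r_\nu$ by its inverse in the proof would give the exponent $-e'+\pair{2\rho}{\nu}$ in place of $-e(\nu)$.
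\end{remark}

Combining Proposition \ref{prop:cell} with Theorem \ref{thm:upper} and Proposition \ref{prop:sharp}, we obtain the exact range of degrees for a cell.

\begin{corollary}\label{cor:cells}
Let $\nu\in Z$. If $\calF\in\pD$, then $V^i_\nu(\calF)=0$ for $i>d^+(Z)$. There is an $\calF\in\pD$ with $V^i_\nu(\calF)\ne0$ for $i=d^+(Z)$.
\end{corollary}

\section{Shimura varieties}

From now on $(G,X)$ is of abelian type and $G_{\Qp}$ is quasi-split. In this section $\calV$ is a local system of finite $\Lambda$-modules.

\subsection{Igusa stacks}
Let $\calS=\varprojlim_{K_p'}\Sh_{K_p'K^p}^\diamondsuit$ over $E_v$, and let $\pi:\calS\to\Fl$ be the Hodge--Tate period map. The next theorem, which extends work of Zhang \cite{Zha} and of \cite{DHKZ1}, is \cite[Theorem D]{Kim} for Hodge type and the main result of \cite[\S1.2]{DHKZ2} for abelian type. We need the version for the whole Shimura variety, rather than for its good reduction locus.

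\begin{theorem}\label{thm:igusa}
There are a v-stack $\mathrm{Igs}$ over $k$, a map $\bar\pi:\mathrm{Igs}\to\Bun_G$, and a $G(\Qp)$-equivariant isomorphism
\[
\calS^\natural\cong\Fl^\natural\times_{\Bun_G}\mathrm{Igs}
\]
over $\Fl^\natural$. The $K^p$-torsor of prime-to-$p$ level structures descends to $\mathrm{Igs}$.
\end{theorem}

This formulation includes the Hecke and Frobenius compatibilities which are part of the definition of an Igusa stack in \cite{Kim}. In particular $\calV$ descends to $\mathrm{Igs}$, and we put $\calF=\bar\pi_!\calV$. Base change gives $\BL^*\calF=\pi_!\calV$, and hence a $G(\Qp)\times W_{E_v}$-equivariant isomorphism
\begin{equation}\label{eq:global}
\varinjlim_{K_p'}H^i_c(\Sh_{K_p'K^p},\calV)\cong H^i(\Fl_C,\BL^*\calF);
\end{equation}
see \cite[\S8.4]{DHKZ1} and \cite[\S5]{DHKZ2}.

\subsection{Fibers of the Hodge--Tate period map}
We need to know that $\calF\in\pD$. Results of this kind appear in \cite{CS1,CS2,HL,DHKZ1}. We include a proof in our generality, following the method of \cite[\S6.1]{CS1}.

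Let $y$ be a point of rank one of the adic space $\Fl_C$. Its completed residue field is a valued field, and we let $m(y)$ be the transcendence degree over $k$ of the residue field of this valued field. Let $\bar y$ be a geometric point of rank one above $y$, and let $\calS_{\bar y}$ be the fiber of $\pi$.

\begin{proposition}\label{prop:fiber}
Let $\calL$ be a local system of finite $\Lambda$-modules on some $\Sh_{K_p'K^p,C}$. Then $H^i_c(\calS_{\bar y},\calL)=0$ for $i>d-m(y)$.
\end{proposition}

\begin{proof}
\emph{Step 1: data of Hodge type, with $K^p$ sufficiently small.} Embed $\Fl_C$ in the flag variety $\Fl'$ of a Siegel datum. By \cite[Theorem 4.1.1]{Sch}, the varieties $\Sh_{K_p'K^p,C}$ have compatible projective compactifications whose limit is a perfectoid space $\calS^*$, and $\pi$ extends to a map $\calS^*\to\Fl'$. Moreover, $\Fl'$ is covered by affinoids $V$ with the following property: $\calS^*_V$ is affinoid perfectoid, it is the limit of affinoids $U$ of finite level, and the functions of finite level are dense. This property is inherited by rational subsets and finite \'etale covers of $V$. It therefore holds for a cofinal system of \'etale neighborhoods $V$ of $\bar y$ in $\Fl'$. Writing $j$ for the inclusion of the open Shimura variety, we have
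\[
H^i_c(\calS_{\bar y},\calL)=\varinjlim_VH^i(\calS^*_V,j_!\calL).
\]

Put $m=m(y)$, let $i>d-m$, and let $\eta\in H^i(\calS_V^*,j_!\calL)$. After shrinking $V$, choose $f_1,\dots,f_m\in\mathcal O^+(V)$ whose residues at $y$ are algebraically independent over $k$. These residues define a geometric generic point $\zeta$ of $\bbA^m_k$. Choose an affinoid $U$ of finite level from which $\eta$ is pulled back, and on which there are functions $g_s\in\mathcal O^+(U)$ with $g_s\equiv f_s\pmod p$ on $\calS_V^*$. The special fiber $U_0$ of $\operatorname{Spf}\mathcal O^+(U)$ is an affine variety, and the $g_s$ define a map $U_0\to\bbA^m_k$.

Let $\Psi$ be the complex of nearby cycles of $j_!\calL$ on $U_0$. Nearby cycles of Zariski-constructible $\Lambda$-sheaves are constructible and perverse t-exact \cite[Theorem 4.2]{BH}. So the support of $\calH^s(\Psi)$ has dimension at most $d-s$. Its fiber over $\zeta$ has dimension at most $d-m-s$. By Artin's vanishing theorem, $H^i(U_{0,\zeta},\Psi)=0$. Hence $\eta$ vanishes in $H^i(U_0\times_{\bbA^m}W,\Psi)$ for some affine \'etale neighborhood $W$ of $\zeta$.

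Pull $W$ back along $(g_s)$ and along $(f_s)$, lift the results to \'etale formal schemes, and take generic fibers. We get \'etale maps $U_W\to U$ and $V_W\to V$. Their pullbacks to $\calS_V^*$ agree, because $g_s\equiv f_s$. The class $\eta$ vanishes on $U_W$, and $V_W$ is an \'etale neighborhood of $\bar y$. So $\eta$ vanishes in the limit.

\emph{Step 2: the general case.} Consider all Shimura varieties $Y$ over $C$, of neat level, whose adjoint datum is that of $(G,X)$. The period map gives maps $Y^\diamondsuit\to[\Fl_C/G^\ad(\Qp)]$. They are compatible with change of level, Hecke translation and passage to the adjoint datum. Let $Y'$ be finite \'etale over such a $Y$, and let $Y'_{\bar y}$ be its fiber over the point $\bar y$ of this stack. Call $Y'$ \emph{good} if $H^i_c(Y'_{\bar y},\calL)=0$ for all $y$, all $i>d-m(y)$ and all local systems $\calL$ on $Y'$.

If $g:Y''\to Y'$ is finite \'etale and surjective, then $Y''$ is good if and only if $Y'$ is. Indeed, if $Y'$ is good we push local systems forward along $g$. For the converse we use the surjection $g_*g^*\calL\to\calL$, whose kernel is a local system, and descending induction on $i$.

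If $Y$ has level $K_p'K^p$ with $K_p'$ pro-$p$, then $Y_{\bar y}$ is a disjoint union of the spaces $\calS_{h\bar y}/(K_p'\cap Z_G(\Qp))$, for $h$ in a set of coset representatives in $G^\ad(\Qp)$. The cohomology of such a quotient is the space of invariants of a pro-$p$ group acting smoothly, and $m(hy)=m(y)$. So the proposition for a given $K^p$ is equivalent to the goodness of all these $Y$.

Choose a datum of Hodge type with the same adjoint datum as $(G,X)$. By Step 1 its varieties of small level are good. They are finite \'etale over the adjoint Shimura varieties, and $G^\ad(\bbA_f)$ acts transitively on the connected components of the adjoint tower. So the adjoint Shimura varieties are good. Hence so are the varieties of $(G,X)$, first at small level and then at every neat level.
\end{proof}

\begin{corollary}\label{cor:perverse}
We have $\calF\in\pD$.
\end{corollary}

\begin{proof}
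The stalk at $b$ vanishes unless $b\in B(G,\mu^{-1})$. For such $b$, the Newton stratum $\BL^{-1}(b)\subset\Fl_C$ has dimension $d-d_b$, in the sense of chains of specializations; see \cite[Proposition 4.2.23]{CS1} and \cite[Proposition 5.3]{CFS}. The most general point $y$ of a longest chain has rank one and satisfies $m(y)\ge d-d_b$. The stalk of $\calF$ at $b$ is $R\Gamma_c(\calS_{\bar y},\calV)$, which lies in degrees at most $d_b$ by Proposition \ref{prop:fiber}.
\end{proof}

\section{Proof of Main Theorem}

\subsection{The filtration of the Jacquet module}

\begin{proof}[Proof of Theorem \ref{jacquet}]
Number the orbits $Z_1,Z_2,\dots$ so that $e$ is non-increasing. The union $U_s$ of the cells indexed by $Z_1\cup\dots\cup Z_s$ is open in $\Fl$, defined over $E_v$, and stable under $B(\Qp)$. Filter \eqref{eq:global} by the images of the groups $H^i_c(U_{s,C},\BL^*\calF)$. By excision, the $s$-th graded piece is a subquotient of $\bigoplus_{\nu\in Z_s}H^i_c(\Fl_{\nu,C},\BL^*\calF)$. Now apply the exact functor of $N(\Qp)$-coinvariants. Part (1) follows from Proposition \ref{prop:cell}, and part (2) from Corollaries \ref{cor:cells} and \ref{cor:perverse}.
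\end{proof}

\subsection{Passage to finite level}

\begin{proof}[Proof of Theorem \ref{main}]
By choosing a lattice and passing to an inverse limit, we may assume in (1) and (2) that $\calV$ is finite.

(2) Let $\nu\in Z$ and $m=|Z|$. The extension $E_\nu/E_v$ is unramified of degree $m$, so the transfer map sends $\Frob$ to $\Frob^m$. Therefore $\Frob^m$ corresponds to $p\in E_\nu^\times$. It follows that $r_\nu(\Frob^m)=\tilde\nu(p)$ and $|\Frob^m|=q^{-m}$. Neither $\tilde\nu$ nor $e(\nu)$ depends on the choice of $\nu\in Z$. So by Theorem \ref{jacquet}(1) the operator
\[
\Frob^m-q^{m\,e(\nu)}\tilde\nu(p)
\]
kills $\mathrm{gr}_Z$. These operators commute and preserve the filtration. By Theorem \ref{jacquet}(2), their product over the orbits with $d^+(Z)\ge i$ kills the whole module of coinvariants. Since $I$ is pro-$p$, the group $H^i_c(\Sh_{IK^p},\calV)$ is the module of $I$-invariants in \eqref{eq:global}. Lemma \ref{lem:jacquet} now gives $P_i^+(\Frob)=0$.

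(1) Repeat this argument with the opposite Borel subgroup $B'$, the degree $2d-i$, and the dual local system $\calV^\vee$. This replaces $u$ by $u'$, $e(\nu)$ by $d-e(\nu)$, and $d^+(Z)$ by $2d-d^-(Z)$. So $H^{2d-i}_c(\Sh_{IK^p},\calV^\vee)$ is killed by
\[
\prod_{d^-(Z)\le i}\bigl(\Frob^m-q^{m(d-e(\nu))}u'_{\tilde\nu}\bigr).
\]
Under Poincar\'e duality, the adjoint of $\Frob$ is $q^d\Frob^{-1}$ and the adjoint of $[IgI]$ is $[Ig^{-1}I]$. Hence the adjoint of $u'_\lambda$ is $u_\lambda^{-1}$. The adjoint of the factor indexed by $Z$ is therefore
\[
q^{md}\Frob^{-m}-q^{m(d-e(\nu))}u_{\tilde\nu}^{-1}=-q^{m(d-e(\nu))}\,\Frob^{-m}\,u_{\tilde\nu}^{-1}\,P_Z(\Frob).
\]
This is a unit times $P_Z(\Frob)$, which proves (1).

(3) Let $\mathrm{pr}:\Sh_{IK^p}\to\Sh_{K_pK^p}$ be the projection. For $h$ in the Hecke algebra of $I$ over $\bbZ[1/p]$, the composite $\mathrm{pr}_*\circ h\circ\mathrm{pr}^*$ is the action of the spherical Hecke operator $[K_p:I]\,\varepsilon h\varepsilon$, which has coefficients in $\bbZ[1/p]$. Both $\mathrm{pr}_*$ and $\mathrm{pr}^*$ commute with $\Frob$. So (3) follows from (1) and (2).
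\end{proof}

With rational coefficients $\mathrm{pr}^*$ is injective. Thus Conjecture \ref{conj} for $(G,X)$ follows from Theorem \ref{main}(1), Lemma \ref{lem:jacquet} and Proposition \ref{prop:factor}.

\subsection{Shifted relations}
For ball quotients, Theorem \ref{main} gives new relations involving the Hecke polynomial itself. For a compact variety and rational coefficients they also follow from the hard Lefschetz theorem, which is not available in general.

\begin{corollary}\label{cor:shift}
In the situation of Theorem \ref{main}, suppose that $X$ is a union of complex balls and that $G_{\Qp}$ is split. Suppose that $\calV$ is a $\bbQ_\ell$-local system or that $\ell\nmid[K_p:I]$. Then
\[
H_{G,X}(p^j\Frob)=0\quad\text{on }H^i(\Sh_{K_pK^p},\calV)\qquad\text{for }0\le j\le d-i.
\]
\end{corollary}

\begin{proof}
In the notation of \S\ref{sec:examples}, put $\theta_s=p^su_{\nu_s}$. We let these operators act on the vectors fixed by the Iwahori subgroup $T(\bbZ_p)I$. Let $T_s$ be the standard generator of the Iwahori--Hecke algebra attached to the simple reflection exchanging $\nu_s$ and $\nu_{s+1}$. By the Bernstein relations \cite[\S3]{Lus}, $T_s$ commutes with $\theta_l$ for $l\ne s,s+1$, and $T_s\theta_sT_s=p\,\theta_{s+1}$.

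Let $w$ be a $K_p$-fixed class, and let $y$ be an operator commuting with the Hecke algebra. Since $T_sw=pw$, we have
\[
T_s(y-\theta_s)w=(py-\theta_{s+1})w .
\]
Suppose that $\prod_{s=j}^{j+i}(y-\theta_s)w=0$ with $j+i<d$. Applying $T_{j+i},T_{j+i-1},\dots,T_j$ in this order gives $\prod_{s=j+1}^{j+i+1}(py-\theta_s)w=0$. By Theorem \ref{main}(1), the hypothesis holds for $j=0$ and $y=\Frob$. So by induction $\prod_{s=j}^{j+i}(p^j\Frob-\theta_s)w=0$ for all $j\le d-i$. We conclude by Lemma \ref{lem:jacquet} and Proposition \ref{prop:factor}.
\end{proof}

\end{document}
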